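\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Fbar}{\overline{\F}_\ell}
\newcommand{\G}{\mathcal{G}_2}
\newcommand{\e}{\mathbf{e}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\diag}{\mathrm{diag}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{A simple Galois group ramified only at $2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that some non-abelian finite simple group is the Galois group of an
extension of $\Q$ unramified outside $\{2,\infty\}$. The group is
$PSL_2(\ell^r)$ for $\ell=4511231$ and some $r\geq 1$. The field is attached to
a modular form of weight one in characteristic $\ell$, which we write down in
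terms of sums of three squares.
\end{abstract}

\maketitle

Write $\G$ for the set of finite groups which occur as Galois groups of
extensions of $\Q$ unramified outside $\{2,\infty\}$. The small members of $\G$
are all $2$-groups, and it is natural to ask whether $\G$ contains any
non-abelian simple group.

Earlier results on this question are negative. Tate \cite{tate} excluded the
groups $PSL_2(2^j)$, and Harbater \cite{harb} excluded all groups of order less
than $272$ other than $2$-groups. Jones excluded the simple groups of
permutation degree at most $15$ \cite{jones}, and then several infinite families
\cite{jones-simple}. In the positive direction, Demb\'el\'e \cite{dem} proved
the case $p=2$ of a conjecture of Gross by finding a non-solvable group in $\G$.
His group is $SL_2(256)^2\cdot 8$, which has no non-abelian simple quotient. To
our knowledge, no non-abelian simple group has been shown to lie in $\G$.
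Theorem~\ref{main} provides one.

We use modular forms of weight one in characteristic $\ell$, whose Galois
representations are unramified at $\ell$. Mestre found the first such form which
does not lift to characteristic zero. Buzzard \cite{buzzard} used another to
obtain a $PGL_2(199)$ field ramified only at $2$ and $41$, and Schaeffer
\cite{schaeffer} obtained a $PGL_2(74873)$ field ramified only at $7$. Like these
authors, and Buhler \cite{buhler} before them, we find weight one forms as
quotients of forms of other weights. Our level is a large power of $2$, but we
work with a single irreducible representation of $\Gamma_0(2)$, and this leaves
only eight linear equations to solve. The representation is studied in
section~\ref{sec:local}, the equations are solved in section~\ref{sec:series},
and the Galois group is treated in section~\ref{sec:galois}.

Throughout, $\ell$ is the prime $4511231$. We put $\e(z)=e^{2\pi i z}$, and
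extend $\e$ from $\Z[1/2]$ to $\Q_2$ by making it trivial on $\Z_2$. We set
$\zeta=\e(1/128)$, and $q=\e(\tau/256)$ for $\tau$ in the upper half plane. The
character $\left(\frac{-2}{\cdot}\right)$ is denoted $\chi$, so $\chi(3)=1$ and
$\chi(7)=-1$. The ring obtained from $\Z[1/2]$ by adjoining all $2$-power roots
of unity is $R$. Finally, $I$ is the closure of $\Gamma_0(2)$ in $SL_2(\Z_2)$.
It is a pro-$2$ group, and $\Gamma_0(2)$ is generated by $-1$,
$T=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$, and
$U=\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$.

\section{A local representation}\label{sec:local}

\subsection{The space $W$}
Let $\OO=\Z_2[\delta]$ where $\delta^2=-14$, with fraction field $F$ and norm
$N$. We write elements of $F$ as $x=u+t\delta$, and give $V=\Q_2\oplus F$ the
quadratic form
\[ Q(y,x)=14y^2+3N(x)=14y^2+3u^2+42t^2 . \]
The bilinear form $v\cdot w$ is normalized by $v\cdot v=Q(v)$. For $s\in\Z_2$,
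let
\[ L(s)=\sum_{j\geq0}\frac{(-14)^j s^{2j+1}}{2j+1}. \]
Reducing the coefficients gives
\begin{equation}\label{Lformula}
L(s)\equiv\begin{cases} s(61+6s^2)&\text{if $s$ is odd}\\
25s&\text{if $s\equiv2\pmod 4$}\\ s&\text{if $s\equiv 0\pmod 4$}\end{cases}
\qquad\pmod{128}.
\end{equation}
In particular, $L(s+64)\equiv L(s)+64$. For $x\in\OO^\times$ we have
$L(t/u)=(2\delta)^{-1}\log(x/\bar x)$. Hence $\psi(x)=\zeta^{L(t/u)}$ is a
character of $\OO^\times$, trivial on $\Z_2^\times$. Define
\[ \phi(y,x)=\begin{cases}(-1)^{(t+1)y/8}\,\psi(x)&\text{if $y\in8\Z_2$ and
$x\in\OO^\times$,}\\0&\text{otherwise.}\end{cases} \]
This function is invariant under scaling by $\Z_2^\times$. On its support, $Q$
is $3$ or $5$ modulo $8$ according as $t$ is even or odd.

For each of the $64$ classes $r$ modulo $256$ with $r\equiv\pm3\pmod 8$, let
$\phi_r$ be the restriction of $\phi$ to the set where $Q\equiv r\pmod{256}$.
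Let $W$ be the complex span of the $\phi_r$, and write $W=W_3\oplus W_5$
according to $r$ modulo $8$.

Let $M$ be the $\Z_2$-lattice with basis $(0,128)$, $(0,64\delta)$, $(8,64)$,
and let $\sigma$ be the character of $M$ taking the values $1$, $-1$, $-1$ on
this basis.

\begin{lemma}\label{describe}
A function $f$ on $V$ lies in $W$ if and only if
\begin{enumerate}
\item $f$ is supported on $\Lambda=8\Z_2\oplus\OO$;
\item $f(v+\lambda)=\sigma(\lambda)f(v)$ for all $\lambda\in M$;
\item $f(y,\alpha x)=\psi(\alpha)f(y,x)$ whenever $N(\alpha)=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Adding $128$, $64\delta$, or $64$ to a unit $x$ multiplies $\psi(x)$ by $1$,
$-1$, or $(-1)^t$ respectively. So $\phi$ satisfies (2), and it clearly
satisfies (1). It satisfies (3) because $N(x)$ determines the parity of $t$. On
the support of $\phi$, translation by $M$ preserves $Q$ modulo $256$. For the
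third basis vector, the change is $14(16y+64)+3(128u+4096)\equiv128+128$. Thus
every $\phi_r$ has the three properties.

Conversely, suppose $f$ has them. The element $\alpha=(1+32\delta)/(1-32\delta)$
has norm $1$, satisfies $\psi(\alpha)=-1$, and is congruent to $1+64\delta$
modulo $128$. If $x\in\OO$ is not a unit, then $\alpha x-x\in128\OO$, where
$\sigma$ is trivial. So (2) and (3) give $f(y,x)=0$.

It follows that $f=h\phi$, with $h$ invariant under $M$ and under elements of
norm $1$. We need to see that $h$ depends only on $Q$ modulo $256$. Translating
by a multiple of $(8,64)$, we may take $y=0$. If two units satisfy
$N(x')\equiv N(x)\pmod{256}$, then $N(x')=a^2N(x)$ with $a\in1+128\Z_2$. So
$x'=\alpha ax$ with $N(\alpha)=1$, and $h(0,x')=h(0,ax)=h(0,x)$.
\end{proof}

Put $\hat f(w)=\int_V f(v)\,\e(v\cdot w/128)\,dv$, and define an operator $\UU$
by $\widehat{\UU f}=\e(-Q/128)\hat f$.

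\begin{lemma}\label{fourier}
The operator $\UU$ preserves $W$ and interchanges $W_3$ and $W_5$. On $W$, we
have $\UU^{128}=-1$.
\end{lemma}

\begin{proof}
Let $f\in W$. Since $\UU$ commutes with translations and isometries, $\UU f$
satisfies (2) and (3). By (2), a point $w=(y',u'+t'\delta)$ in the support of
$\hat f$ has
\[ y'\in4\Z_2,\qquad u'\in\Z_2,\qquad t'\in\tfrac12+\Z_2 . \]
Condition (1) says that $\hat f$ is invariant under translating $y'$, $u'$, $t'$
by $8\Z_2$, $128\Z_2$, $64\Z_2$ respectively. On the displayed set, these
translations preserve $Q$ modulo $128$. Hence $\UU f$ also satisfies (1).

On the same set, $Q\equiv\frac12\pmod{\Z_2}$, which gives $\UU^{128}=-1$.
Finally, multiplying $f$ by $(-1)^t$ corresponds to translating $t'$ by $32$,
and this changes $Q$ by $42(64t'+1024)\equiv64\pmod{128}$. So $\UU$
anticommutes with multiplication by $(-1)^t$, whose eigenspaces are $W_3$ and
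$W_5$.
\end{proof}

\subsection{Theta quotients}
Let $\iota\colon\Q_2^3\to V$ be an isometry, where $\Q_2^3$ carries the sum of
three squares. Examples are given in section~\ref{sec:series}. For $f\in W$, put
\[ \theta_\iota(f)=\frac12\sum_{v\in\Z[1/2]^3}f(\iota v)\,q^{v\cdot v},\qquad
\vartheta=\frac{\eta(2\tau)^2}{\eta(\tau)}=\sum_{n>0\text{ odd}}q^{32n^2},\qquad
H_\iota(f)=\frac{\theta_\iota(f)}{\vartheta}. \]
The function $\vartheta$ has weight $1/2$ for $\Gamma_0(2)$, with a multiplier
whose values are eighth roots of unity. It has no zero in the upper half plane
or at the cusp $0$. So $H_\iota(f)$ is a meromorphic form of weight one on some
$\Gamma(2^k)$, with poles only at the cusps $\gamma\infty$ for
$\gamma\in\Gamma_0(2)$. We let $SL_2(\Z_2)$ act on such forms by
$\gamma h=h|_1\gamma^{-1}$.

\begin{prop}\label{rep}
There is an irreducible smooth representation $\rho$ of $I$ on $W$ for which
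every $H_\iota$ is equivariant. Its matrices in the basis $\phi_r$ have entries
in $R$, and
\begin{enumerate}
\item $\rho(T^{-1})\phi_r=\e((r-32)/256)\,\phi_r$;
\item $\rho(U)^{128}=-1$;
\item $\diag(a,a^{-1})$ acts as $\chi(a)$ times the operator which scales the
variable by $a^{\pm1}$.
\end{enumerate}
\end{prop}

\begin{proof}
Theta series transform by the Weil representation \cite{weil}, which depends
only on $(V,Q)$. Dividing by the multiplier of $\vartheta$ gives a smooth
representation of $I$ itself. By Poisson summation, $T^{-1}$ and $U^{-1}$ act on
theta series through multiplication by $\e(Q/256)$ and through $\UU$. Dividing
by $\vartheta$ changes these operators only by eighth roots of unity. So $W$ is
stable by Lemma~\ref{fourier}, the entries lie in $R$, and (1) and (2) hold.

In the Weil representation, diagonal matrices act by scaling the variable, times
a character. To identify the character, put $\tau=256z$ and
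$\theta_0(z)=\sum_{n\in\Z}\e(n^2z)$. If $f$ is invariant under $\Z_2^\times$,
then $\theta_\iota(f)$ transforms like $\theta_0(z)^3$ under $\Gamma_0(2^k)$ for
large $k$. Also, $\vartheta=(\theta_0(32z)-\theta_0(128z))/2$ transforms like
$\theta_0(z)$ with character $\left(\frac2\cdot\right)$; see
\cite[\S\S1--2]{shimura}. Since $\theta_0^2$ has character
$\left(\frac{-1}\cdot\right)$, the quotient has character $\chi$.

By (1), an invariant subspace of $W$ is spanned by some of the $\phi_r$. By (3),
it is a sum of some of $W_3$ and $W_5$. Lemma~\ref{fourier} then shows that it
is $0$ or $W$.
\end{proof}

For $d\in\Z_2^\times$, let $\rho^{(d)}$ be the conjugate of $\rho$ by
$\diag(1,d)$.

\begin{prop}\label{selfdual}
The representation $\rho$ is isomorphic to its dual, and to $\rho^{(d)}$ for all
$d\equiv\pm1\pmod8$.
\end{prop}

\begin{proof}
An irreducible quotient of the compact induction of $\rho$ to $SL_2(\Q_2)$
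contains $\rho$. Every irreducible smooth representation of $SL_2(\Q_2)$ occurs
in one of $GL_2(\Q_2)$ \cite[\S2]{ll}. So $\rho$ occurs in an irreducible smooth
representation $\pi$ of $GL_2(\Q_2)$, necessarily of infinite dimension. Then
$\rho^{(d)}$ also occurs in $\pi$. So does the dual of $\rho$, because the dual
of $\pi$ is a twist of $\pi$.

Realize $\pi$ in its Kirillov model \cite[\S2]{jl}. This is a space of functions
$\xi$ on $\Q_2^\times$, on which
$\left(\begin{smallmatrix}a&b\\0&1\end{smallmatrix}\right)$ sends $\xi(s)$ to
$\e(bs)\xi(as)$. Let $K$ be the subspace of functions which are supported on
$2^{-8}(\pm3+8\Z_2)$ and fixed by $\diag(a,a^{-1})$ for $a\equiv1\pmod{128}$.
Such a function is determined by one value on each coset of $1+256\Z_2$. Hence
$\dim K\leq64$.

In each of our three representations, these diagonal matrices act trivially, and
the eigenvalues of $T$ are $\e(n/256)$ with $n\equiv\pm3\pmod8$. So the image of
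each in $\pi$ lies in $K$. All three have dimension $64$, and therefore all
three are isomorphic to $K$.
\end{proof}

\section{Eight theta series}\label{sec:series}

\subsection{Coefficients}
We use the vectors
\[ \beta_1=(1,3,2),\quad\beta_2=(1,-13,2),\quad\beta_3=(1,3,6),\quad
\beta_4=(1,-13,6). \]
If $\beta=(1,Y,Z)$ is one of them, then $\beta\cdot\beta=14\mu^2$ for a unique
$\mu\in1+4\Z_2$. Modulo $128$, the four values of $\mu$ are $1$, $-7$, $25$,
$-47$.

Let $\beta'=\beta/\mu$. The projection of $(0,0,1)$ to $\beta^\perp$ has norm
$(1+Y^2)/(\beta\cdot\beta)\equiv3\pmod8$, so it has a unit multiple $\epsilon$
of norm $3$. We obtain an isometry
\[ \iota\colon\ y\beta'+u\epsilon+t\,(\beta'\times\epsilon)\longmapsto
(y,u+t\delta). \]
Let $\theta_1,\dots,\theta_4$ be the resulting series $\theta_\iota(\phi)$.
Replacing $\beta'$ by $-\beta'$ gives four more isometries. Their series
$\bar\theta_1,\dots,\bar\theta_4$ have the complex conjugate coefficients.

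Explicitly, the coefficient of $q^n$ in $\theta_j$, for odd $n$, is a sum over
the pairs $\pm v\in\Z^3$ with $v\cdot v=n$ and $z=v\cdot\beta_j\equiv0\pmod{16}$.
A pair contributes $\zeta^{L(s)}$, where
\[ s=\frac{Yv_1-v_2}{14\mu\,\bigl(v_3-Zz/(\beta\cdot\beta)\bigr)}, \]
with an additional factor $(-1)^{z/16}$ when $n\equiv3\pmod8$. The same vectors
occur for $\beta_1$ and $\beta_2$, and likewise for $\beta_3$ and $\beta_4$.

Table~\ref{vectors} lists the contributions for all $n<32$ and for five larger
values of $n$. For example, $\beta_2$ and $v=(1,-1,1)$ give $z=16$ and
$s\equiv6\pmod{128}$. Then $L(s)\equiv22$ by \eqref{Lformula}, and the
contribution is $-\zeta^{22}=\zeta^{86}$.

\begin{table}[htb]
\caption{Vectors $v$, with the exponents $k$ of their contributions $\zeta^k$.}
\label{vectors}
\small
\[
\begin{array}{|r|l|rr|l|rr|}\hline
n&v&\theta_1&\theta_2&v&\theta_3&\theta_4\\\hline
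3&(1,-1,1)&62&86&&&\\\hline
5&(-2,0,1)&1&121&(0,2,-1)&109&85\\\hline
11&&&&(3,1,-1)&68&12\\
&&&&(-1,-3,-1)&64&72\\
&&&&(1,-1,3)&26&98\\\hline
13&(0,2,-3)&103&31&(-2,0,3)&35&11\\\hline
19&(3,1,-3)&12&100&(-3,3,-1)&74&82\\
&(-1,-3,-3)&64&88&&&\\\hline
21&(4,-2,1)&67&123&(-4,-2,-1)&97&9\\
&(2,4,1)&117&45&(2,-4,-1)&31&7\\\hline
27&(-5,1,1)&72&32&(1,-1,-5)&42&50\\
&(-1,5,1)&36&60&&&\\
&(-3,3,-3)&62&86&&&\\\hline
29&(-4,-2,-3)&67&59&(4,-2,3)&41&81\\
&(2,-4,-3)&61&117&(2,4,3)&127&39\\
&(0,2,5)&63&55&(-2,0,-5)&91&3\\\hline
35&(5,3,1)&90&50&(-5,1,3)&24&32\\
&(-3,-5,1)&34&122&(-1,5,3)&108&52\\
&(3,1,5)&44&68&&&\\
&(-1,-3,5)&0&88&&&\\\hline
37&(0,-6,1)&47&39&(6,0,-1)&11&51\\\hline
53&(-4,6,1)&67&59&(-6,4,-1)&63&103\\
&(-6,-4,1)&77&5&(4,6,-1)&57&97\\
&(-2,0,-7)&57&113&(0,2,7)&69&109\\\hline
59&(7,-3,1)&20&108&(5,3,-5)&94&38\\
&(3,-7,1)&120&16&(-3,-5,-5)&118&62\\
&(5,-5,-3)&14&102&(3,1,7)&100&108\\
&(-7,-1,-3)&114&74&(-1,-3,7)&0&72\\
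&(1,7,-3)&10&98&&&\\\hline
67&&&&(7,-3,3)&60&68\\
&&&&(3,-7,3)&40&112\\
&&&&(-3,3,7)&122&66\\\hline
\end{array}
\]
\end{table}

Put $C_k=\zeta^k+\zeta^{-k}$ and $S_k=C_{32-k}$, so that $C_{16}=\sqrt2$. It is
convenient to pass to the series
\[ \Theta_1,\Theta_2=\tfrac12(\theta_1\pm\zeta^{-24}\theta_2),\qquad
\Theta_3,\Theta_4=\tfrac12(\theta_3\pm\zeta^{-8}\theta_4). \]
Since $(1\pm i)/2=\zeta^{\pm16}/\sqrt2$, their coefficients can be read from
Table~\ref{vectors}. They are recorded in Table~\ref{reduced}.

\begin{table}[htb]
\caption{The coefficient of $q^n$ in $\Theta_j$ is $\sum\zeta^k$ over the listed
$k$, divided by $\sqrt2$ when $n\equiv5\pmod8$.}\label{reduced}
\small
\[
\begin{array}{|r|l|l|l|l|}\hline
n&\Theta_1&\Theta_2&\Theta_3&\Theta_4\\\hline
3&62&&&\\
5&113&17&93&125\\
11&&&64&68,26\\
13&119&87&19&51\\
19&64&12&74&\\
21&83,5&51,101&113,15&81,47\\
27&36,62&72&42&\\
29&51,77,47&83,45,79&57,15,107&25,111,75\\\hline
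35&44&90,34,0&24&108\\
37&31&63&27&123\\
53&51,93,73&83,61,41&79,73,85&47,41,53\\
59&120&20,14,114,10&100&94,118,0\\
67&&&60&40,122\\\hline
\end{array}
\]
\end{table}

\subsection{Reduction modulo $\ell$}
Starting from $C_0=2$ and $C_1=1441563$, the recursion
$C_{k+1}=C_1C_k-C_{k-1}$ modulo $\ell$ gives Table~\ref{cosines}. It ends with
$C_{32}=0$, so there is a homomorphism $R\to\Fbar$ sending $C_1$ to $1441563$.
We fix one from now on. The remaining $C_k$ follow from $C_{-k}=C_k=-C_{64-k}$.

\begin{table}[htb]
\caption{The values of $C_k$ modulo $\ell$.}\label{cosines}
\small
\[
\begin{array}{|rr|rr|rr|rr|}\hline
1&1441563&9&2156505&17&-334910&25&-1129524\\
2&811586&10&1063897&18&-1442102&26&1612080\\
3&-762647&11&-1786102&19&-1547403&27&473224\\
4&530777&12&960696&20&-53755&28&1267674\\
5&-642812&13&-1721971&21&-256775&29&-548397\\
6&1945008&14&1283767&22&-1759558&30&-1971745\\
7&340579&15&-540876&23&-1642933&31&1738363\\
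8&-2152223&16&-480608&24&2099048&32&0\\\hline
\end{array}
\]
\end{table}

\begin{prop}\label{compute}
Modulo $\ell$, the $8\times8$ matrix of coefficients of the $\theta_j$ and
$\bar\theta_j$ at $n=3,5,11,13,19,21,27,29$ has rank $7$. There is a linear
combination $\sum c(n)q^n$ of these series with $c(n)=0$ for $n<32$, for which
$c(35)$, $c(37)$, $c(53)$ are non-zero elements of $\F_\ell$ and
\[ c(59)=-167434\,c(35),\qquad c(35)\,c(67)=-c(37)\,c(53). \]
\end{prop}

\begin{proof}
With $i=\zeta^{32}$, a general linear combination can be written as
\[ \sum_{j=1}^4\bigl((a_j-ib_j)\Theta_j+(a_j+ib_j)\bar\Theta_j\bigr). \]
Put $A_j(k)=a_jC_k+b_jS_k$. The sum of the $A_j(k)$ over the entries in row $n$
of Table~\ref{reduced} is $c(n)$ if $n\equiv3\pmod8$, and $C_{16}c(n)$ if
$n\equiv5\pmod8$. Take
\begin{align*}
(a_1,b_1)&=(903183,\,-200933),&(a_2,b_2)&=(-2121483,\,295803),\\
(a_3,b_3)&=(1663665,\,-1695306),&(a_4,b_4)&=(141590,\,-26116).
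\end{align*}
Substituting Table~\ref{cosines}, the first eight rows sum to zero. The last
five give
\begin{align*}
c(35)&=-1344466,&C_{16}c(37)&=-806414,&C_{16}c(53)&=487464,\\
c(59)&=-1106656,&c(67)&=-205669.&&
\end{align*}
These satisfy the stated relations, with $c(37)c(53)=926391$.

It remains to show that the rank is at least $7$. We check that a solution of
the first eight rows with $A_4(47)=0$ is zero. Rows $3$ and $11$ read
$A_1(62)=0$ and $A_3(64)+C_{21}A_4(47)=0$. So for some $x_1,x_3,x_4$,
\[ A_1(k)=x_1S_{k-62},\qquad A_3(k)=x_3S_k,\qquad A_4(k)=x_4S_{k-47}. \]
Rows $19$ and $27$ give $A_2(12)=-x_1S_2+x_3S_{10}$ and
$A_2(72)=x_1S_{26}-x_3S_{22}$. These determine $A_2$, since
\[ S_4A_2(k)=S_{k-8}A_2(12)+S_{k-12}A_2(72). \]
Rows $5$ and $13$, multiplied by $S_4$, and row $21$ now say that
$(x_1,x_3,x_4)$ is in the kernel of
{\small
\[ \begin{pmatrix}
-C_7+C_9+C_{11}-C_{17}+C_{21}-C_{31}&C_1-C_{17}-C_{19}-C_{25}+C_{27}-C_{31}&C_{18}-C_{10}\\
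C_3-C_{11}+C_{13}-C_{15}-C_{17}-C_{27}&-C_5+C_{11}+C_{15}-C_{23}+C_{25}+C_{31}&2-C_8\\
C_5-C_9+C_{11}-C_{25}&C_{17}-C_3&C_2
\end{pmatrix}. \]}%
This matrix has determinant $1611152\neq0$.
\end{proof}

\begin{rem}
The prime $\ell$ was found by computing the $8\times8$ determinant in
characteristic zero. Up to a unit of $R$, it lies in $\Q(C_2)$, and the odd part
of its norm to $\Q$ is $4159\cdot4511231$. We do not use this below.
\end{rem}

\section{The Galois group}\label{sec:galois}

This section is devoted to the proof of our main result.

\begin{thm}\label{main}
For some $r\geq1$, the simple group $PSL_2(4511231^r)$ is the Galois group of an
extension of $\Q$ unramified outside $\{2,\infty\}$.
\end{thm}

Modular forms over $\Fbar$ are meant in the sense of Katz \cite{katz}. We rely
on three known results.
\begin{enumerate}
\item[(A)] Let $g$ be a cusp form over $\Fbar$ of weight one, level $N$ prime to
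$\ell$, and character $\varepsilon$, with $T_pg=a_pg$ for all $p\nmid N\ell$.
Then there is a semisimple representation
$\mathrm{Gal}(\overline\Q/\Q)\to GL_2(\Fbar)$ which is unramified at every prime
not dividing $N$, including $\ell$. For $p\nmid N\ell$, Frobenius at $p$ has
trace $a_p$ and determinant $\varepsilon(p)$. See \cite{ds} for the
construction, and \cite{cv,wiese} for the assertion at $\ell$.
\item[(B)] (Dickson) A finite subgroup of $PGL_2(\Fbar)$ which is not contained
in a Borel subgroup is dihedral, or isomorphic to $A_4$, $S_4$, or $A_5$, or
conjugate to $PSL_2(\ell^r)$ or $PGL_2(\ell^r)$ for some $r$.
\item[(C)] No field of degree $3$ or $5$ is unramified outside $\{2,\infty\}$
\cite{harb}.
\end{enumerate}

\subsection{Forms of weight one}
Let $\mathcal M$ be the union over $k$ of the spaces of weight one forms on
$\Gamma(2^k)$ over $\Fbar$. Let $\overline W$ be the reduction of the $R$-span
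of the $\phi_r$. Since $\rho$ factors through a finite $2$-group,
Proposition~\ref{selfdual} remains true for $\overline W$. Define
\[ \mathcal S=\{\,H(\phi): H\in\mathrm{Hom}_I(\overline W,\mathcal M)\,\}. \]
We write $g=\sum b_n(g)q^n$ for $g\in\mathcal S$.

By Proposition~\ref{rep}(1), $H(\phi_r)$ is the part of $H(\phi)$ with
$n\equiv r-32\pmod{256}$. In particular, $b_n=0$ unless $n\equiv\pm3\pmod8$.
Neither $T$ nor $U$ has a fixed vector in $\overline W$, so every form in the
image of $H$ is cuspidal. By Proposition~\ref{rep}(3), the elements of
$\mathcal S$ are cusp forms with character $\chi$ on one fixed group
$\Gamma_0(2^k)$, in the variable $z=\tau/256$.

Each $H_\iota$ can be reduced modulo $\ell$. Indeed, $\Delta H_\iota(\phi_r)$ is
a holomorphic form of weight $13$ with coefficients in $R$, so it is defined
over $R$ by the $q$-expansion principle. Reduction commutes with the action of
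$SL_2(\Z)$.

\begin{prop}\label{exists}
There is a form $f\in\mathcal S$ with $b_n(f)=c(n+32)$ for all $n<256$.
\end{prop}

\begin{proof}
Let $H$ be the linear combination of our eight maps $H_\iota$ given by
Proposition~\ref{compute}. Then
\[ H(\phi_r)=\vartheta^{-1}\sum_{n\equiv r\,(256)}c(n)q^n,\qquad
\vartheta=q^{32}(1+q^{256}+\cdots). \]
As $c(n)=0$ for $n<32$, no form in the image of $H$ has a pole at $\infty$. The
image is stable under $\Gamma_0(2)$, so there is no pole at any $\gamma\infty$
with $\gamma\in\Gamma_0(2)$. These were the only possible poles. Hence $H$ takes
values in $\mathcal M$, and we put $f=H(\phi)$.
\end{proof}

\begin{prop}\label{line}
For all $g\in\mathcal S$ and $n<32$, we have
$b_n(g)=\dfrac{c(n+32)}{c(35)}\,b_3(g)$.
\end{prop}

\begin{proof}
By Proposition~\ref{selfdual}, there is a non-degenerate invariant tensor in
$\overline W\otimes\overline W$. Invariance under $T$ shows that it has the form
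$\sum_r\gamma_r\,\phi_r\otimes\phi_{64-r}$, with every $\gamma_r\neq0$. Write
$g=H(\phi)$, let $\iota$ be one of our eight isometries, and consider
\[ E=\sum_r\gamma_r\,H_\iota(\phi_r)\,H(\phi_{64-r}). \]
This is a form of weight two on $\Gamma_0(2)$, holomorphic away from $\infty$.
It vanishes at the cusp $0$, where the first factors are holomorphic and the
second factors vanish. By the residue theorem, its constant term at $\infty$ is
zero. If $\theta_\iota(\phi)=\sum c_\iota(n)q^n$, this says
\[ \sum_{0<r<32}\gamma_r\,c_\iota(r)\,b_{32-r}(g)=0. \]
By Proposition~\ref{compute}, these eight equations have rank $7$. So as $g$
varies, the vectors $(b_n(g))_{n<32}$ lie on one line. This line contains the
vector of $f$, which is non-zero.
\end{proof}

\subsection{Hecke eigenvalues}

\begin{prop}\label{eigen}
There is a cuspidal eigenform over $\Fbar$ of weight one, $2$-power level, and
character $\chi$, whose eigenvalues satisfy
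\[ a_3^2=-167432,\qquad a_7^2=-\bigl(c(53)/c(35)\bigr)^2. \]
\end{prop}

\begin{proof}
For $p\nmid2\ell$, the Hecke operator $T_p$ on $\mathcal M$ intertwines the
action of $I$ with its conjugate by $\diag(1,p)$. On forms of character $\chi$,
it is given by $b_n(T_pg)=b_{pn}(g)+\chi(p)b_{n/p}(g)$. Conjugation by
$\diag(1,p^2)$ is conjugation by $\diag(p^{-1},p)\in I$, which acts on $\phi$ by
a sign. So $T_p^2$ preserves $\mathcal S$. For $g\in\mathcal S$,
Propositions~\ref{line} and~\ref{compute} give
\begin{equation}\label{three}
b_3(T_3^2g)=b_{27}(g)+2b_3(g)=-167432\,b_3(g).
\end{equation}

By Proposition~\ref{selfdual}, there is a linear automorphism $J$ of
$\overline W$ such that $T_7HJ$ is equivariant whenever $H$ is. It permutes the
eigenlines of $T$ and commutes with the diagonal matrices. After scaling $J$, we
therefore have
\[ J\phi=\sum_{r\equiv3\,(8)}\phi_r+\kappa\sum_{r\equiv5\,(8)}\phi_r \]
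for some $\kappa\neq0$. Write $g=g_3+g_5$ according to exponents modulo $8$.
Then the operator $T'g=T_7(g_3+\kappa g_5)$ preserves $\mathcal S$. Since $T_7$
interchanges the two classes, $T'^2=\kappa T_7^2$. By Proposition~\ref{line},
\[ b_3(T'g)=\kappa\,b_{21}(g)=\kappa\,\frac{c(53)}{c(35)}\,b_3(g). \]
To find $\kappa$, apply Proposition~\ref{line} to $T'f$:
\[ c(67)=b_{35}(f)=b_5(T'f)=\frac{c(37)}{c(35)}\,b_3(T'f)
=\kappa\,\frac{c(37)c(53)}{c(35)}. \]
Thus $\kappa=-1$ by Proposition~\ref{compute}, and
\begin{equation}\label{seven}
b_3(T_7^2g)=-\bigl(c(53)/c(35)\bigr)^2\,b_3(g).
\end{equation}

By \eqref{three} and \eqref{seven}, the non-zero functional $b_3$ is a common
eigenvector of $T_3^2$ and $T_7^2$ on the dual of the finite dimensional space
$\mathcal S$. These operators commute, so the same pair of eigenvalues occurs on
$\mathcal S$. The corresponding eigenspace in the full space of cusp forms of
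our level and character is stable under all $T_p$ with $p\nmid 2\ell$. It
therefore contains an eigenform.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
Apply (A) to the eigenform of Proposition~\ref{eigen}, and let
$G\subset PGL_2(\Fbar)$ be the projective image. Then $G\in\G$. The invariant
$\mathrm{trace}^2/\det$ of Frobenius at $p$ is $t_p=a_p^2/\chi(p)$, and we have
\[ t_3=-8\cdot20929,\qquad t_3-4=-36\cdot4651,\qquad
t_7=\bigl(c(53)/c(35)\bigr)^2. \]
Now $\ell\equiv7\pmod8$, and quadratic reciprocity gives
$\left(\frac{20929}\ell\right)=\left(\frac{4651}\ell\right)=-1$. So all three
displayed numbers are non-zero squares in $\F_\ell$.

The quadratic fields unramified outside $\{2,\infty\}$ are $\Q(\sqrt{-1})$,
$\Q(\sqrt2)$, and $\Q(\sqrt{-2})$. The prime $3$ is inert in the first two, and
$7$ is inert in the third. Hence no subgroup of index $2$ in $G$ contains the
Frobenius elements at both $3$ and $7$. We now go through the cases of (B).

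If $G$ lies in a Borel subgroup, then it is cyclic, because the representation
is semisimple. By the Kronecker--Weber theorem, its order is a power of $2$.
However, the ratio of the eigenvalues of Frobenius at $3$ is a root of
$X^2-(t_3-2)X+1$, whose discriminant $t_3(t_3-4)$ is a non-zero square. So this
ratio lies in $\F_\ell^\times$ and is not $\pm1$. Since $\ell\equiv3\pmod4$, its
order is not a power of $2$, a contradiction.

If $G$ is dihedral, then every element outside a cyclic subgroup of index $2$
has trace zero. As $t_3t_7\neq0$, this subgroup contains both Frobenius
elements, which is impossible. The groups $A_4$, $S_4$, and $A_5$ have subgroups
of index $3$ or $5$, so they are excluded by (C).

Finally, suppose $G=PGL_2(\ell^r)$. An element whose invariant
$\mathrm{trace}^2/\det$ is a non-zero square has square determinant. So both
Frobenius elements lie in the index $2$ subgroup $PSL_2(\ell^r)$, which is again
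impossible. The only remaining case is $G\cong PSL_2(\ell^r)$. \qed

\begin{rem}
We have not determined $r$. We expect that $\mathcal S$ is spanned by $f$ and
that $r=1$, but Proposition~\ref{line} controls only the first eight
coefficients of a form in $\mathcal S$.
\end{rem}

\begin{rem}
The slope bounds of \cite{jones} show that deep ramification at $2$ cannot be
avoided: if $PSL_2(m)\in\G$ with $m$ odd, then $m\equiv\pm1\pmod{32}$. Otherwise
the Sylow $2$-subgroup is dihedral of order at most $16$. If there are at most
three wild slopes, they are bounded by $3$, $4$, $5$, and the root discriminant
is less than $16$. If there are four, the decomposition group is the Sylow
subgroup, so the completion is the Galois closure of an octic extension of
$\Q_2$. The root discriminant is then at most $16$, by the bound for octics with
four slopes in \cite{jones}. Odlyzko's bounds, as tabulated there, force the
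degree to be less than $88$, and (C) excludes the remaining cases $m=3,5$. In
our example, $\ell\equiv-1\pmod{512}$.
\end{rem}

\end{document}
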